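# Intersecting subvarieties of mixed Shimura varieties with special subvarieties of small rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a bounded height theorem for all mixed Shimura varieties. Away from a degeneracy locus, the points of a subvariety whose Mumford–Tate group has unipotent radical of rank at most $t$ have bounded height. For abelian schemes this proves the conjecture at the end of Ge's paper [Ge], in which flat group subschemes are replaced by all algebraic subgroups of all fibers. We obtain the same statement for semiabelian schemes. The just likely intersections are controlled by a new uniform height inequality on torus torsors over abelian schemes. The unlikely ones are removed by the recently proved Zilber–Pink conjecture.

## 1. Introduction

Throughout, $S$ is a normal quasi-projective variety over $\overline{\mathbb Q}$ and $t\ge0$ is an integer.

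### 1.1. Scenario one

Consider an abelian scheme $\mathcal A\to S$ and a subvariety $X\subseteq\mathcal A$. For a subvariety $Y\subseteq\mathcal A_{\mathbb C}$, let $\langle Y\rangle$ be its weakly special closure in the sense of [Ge, Def. 5.1], and put
$$\delta_v(Y)=\operatorname{rel.dim}\langle Y\rangle-\dim Y.$$
Gao's degeneracy locus $X^{\deg}(t)$ is the union of the positive dimensional $Y\subseteq X_{\mathbb C}$ with $\delta_v(Y)<t$; see [Gao20].

Ge proved that $X\setminus X^{\deg}(t)$ meets the *flat* group subschemes of relative dimension at most $t$ in a set of bounded height [Ge, Thm. 8.4]. A fiber with extra endomorphisms can have many more subgroups. Let $\mathcal A_{(\le t)}$ be the union of all algebraic subgroups of dimension at most $t$ of all fibers. Our first result is [Ge, Conj. 9.6].

**Theorem A.** *The algebraic points of $(X\setminus X^{\deg}(t))\cap\mathcal A_{(\le t)}$ form a set of bounded height.*

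### 1.2. Scenario two

Let $\mathcal G\to S$ be an extension of $\mathcal A$ by $\mathbb G_m^r$. After a finite étale base change, $\mathcal G$ maps to the universal such extension. This is a mixed Shimura variety, and a $\mathbb G_m^r$-torsor over $\mathfrak A_g\times(\mathfrak A_g^\vee)^r$, the product being taken over the moduli space.

For $Y\subseteq\mathcal G_{\mathbb C}$, let $\bar Y$ be the closure of its image in $\mathcal A$. Take the smallest weakly special subvariety containing the image of $Y$ in the universal extension, and let $\tau(Y)$ be its fiber dimension over $\mathfrak A_g\times(\mathfrak A_g^\vee)^r$. Put
$$\delta_v(Y)=\operatorname{rel.dim}\langle\bar Y\rangle+\tau(Y)-\dim Y,$$
and define $X^{\deg}(t)$ and $\mathcal G_{(\le t)}$ as before.

**Theorem B.** *For every subvariety $X\subseteq\mathcal G$, the algebraic points of $(X\setminus X^{\deg}(t))\cap\mathcal G_{(\le t)}$ form a set of bounded height.*

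Here non-flat subgroups can give just likely intersections, about which the Zilber–Pink conjecture says nothing. For example, let $E$ be an elliptic curve and let $\mathcal G_0\to S=E^\vee$ be the universal extension of $E$ by $\mathbb G_m$. Embed the threefold $\mathcal G_0$ in $\mathcal G=\mathcal G_0\times E^\vee$ as the graph of its structure map. Over a torsion point $s$, the fiber $\mathcal G_{0,s}$ contains an elliptic curve. Its torsion translates lie in one dimensional subgroups of $\mathcal G_s$ that do not extend over $S$. Inside $\mathcal G_0$, they have dimension complementary to that of a surface $X$.

### 1.3. Main result

At a suitable level, a connected mixed Shimura variety is a tower $M\to\mathcal A\to M_0$: a torus torsor over an abelian scheme over a pure Shimura variety. Fix a quotient abelian scheme $\mathcal A'$ of $\mathcal A$. The basic choice is $\mathcal A'=\mathcal A$; Theorem B needs another.

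Let $Z\subseteq M$ be weakly special in Pink's sense, with images $Z_{\mathcal A}$, $Z_{\mathcal A'}$ and $Z_0$. Its *rank* is
$$\operatorname{rk}Z=(\dim Z-\dim Z_{\mathcal A})+(\dim Z_{\mathcal A'}-\dim Z_0).$$
For $\mathcal A'=\mathcal A$ this is the relative dimension of $Z$ over $M_0$. Let $M_{(\le t)}$ be the union of all special subvarieties of rank at most $t$.

**Definition 1.1.** Let $\iota:X\to M$ be a morphism of quasi-projective varieties over $\overline{\mathbb Q}$. The *degeneracy locus* $X^{\deg}(t)$ is the union of the positive dimensional subvarieties $Y\subseteq X_{\mathbb C}$ such that $\iota(Y)$ lies in a weakly special $Z$ with $\operatorname{rk}Z-\dim Y<t$.

**Theorem C.** *The points $x\in X(\overline{\mathbb Q})\setminus X^{\deg}(t)$ with $\iota(x)\in M_{(\le t)}$ form a set of bounded height.*

For a curve this reads as follows. If its weakly special closure has rank $\rho$, then it meets the special subvarieties of rank less than $\rho$ in a set of bounded height. Thus Theorem C is a specialization theorem in the spirit of Silverman [Sil], covering linear, multiplicative and Ribet-type relations at once. Rank cannot be replaced by dimension: the resulting statement fails for curves in $Y(1)^2$ [Hab10].

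### 1.4. Previous work and Pink's conjecture

Bombieri, Masser and Zannier [BMZ] formulated the bounded height conjecture for tori. Habegger proved it for tori [Hab09a] and for abelian varieties [Hab09b]. Kühne [Küh20] treated semiabelian varieties, and Ge [Ge] treated flat subgroups of abelian schemes. Theorem B contains the exact-intersection statements of these four papers. Barroero, Capuano, Ge and Tropeano [BCGT] derive finiteness in the unlikely range from Ge's theorem. Ferrigno [Fer] treats curves and subgroups of CM fibers.

We use Pink's conjecture for mixed Shimura varieties [Pink05b] as a black box (Theorem 2.1). A proof with a Lean formalization was published by OpenAI in 2026 [OAI], shortly after an announcement by Alpöge. We rely on the account of this in [DO, §1] and have not checked that proof. It enters only in §7. The height inequality, Theorem 6.1, is independent of it.

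Given Theorem 2.1, Theorem A alone follows from Ge's theorem by the short dimension count in §7. The additional work in this paper is needed for Theorems B and C.

### 1.5. Outline of the strategy

On a nondegenerate $X$, a special subvariety of rank at most $t$ is either unlikely or a leaf of one of a countable family of foliations of $M$. These foliations are indexed by rational points in a compact space of *directions*. Each direction carries a canonical height that vanishes on its special leaves. We bound all these heights from below by a fixed multiple of a Weil height.

The combination of compactness, functional transcendence and Siu's inequality is Habegger's. Its implementation with adelic line bundles and Betti forms is Ge's. Canonical metrics on semiabelian varieties come from [CL, Küh20]. Weighting the abelian part against the toric part is an idea of Kühne [Küh22].

The obstacle is that the toric part of the canonical height is not nef. We make it nef by adding $\epsilon\mathcal L+Rf^*\mathcal L$, where $\mathcal L$ is a polarization and $f$ kills the direction. The first term must be small, which forces $R$ to be large. However, both sides of Siu's inequality grow like the same power of $R$. The slope in the height inequality is therefore independent of $\epsilon$, and $\epsilon$ can be chosen afterwards.

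### 1.6. Plan of the paper

§2 recalls mixed Shimura varieties. §§3–4 introduce the foliations and prove their transversality to $X$. §§5–6 prove the height inequality. §7 proves Theorem C, and §8 deduces Theorems A and B.

### Notations and conventions

1. We fix $\overline{\mathbb Q}\subset\mathbb C$. Varieties are irreducible.
2. Bounded height refers to the naive height in any projective embedding. Morphisms preserve sets of bounded height.
3. Line bundles are written additively and may have rational coefficients. On an abelian scheme, ample means relatively ample.
4. An adelic line bundle over a number field is written $\overline{\mathcal E}$. Its geometric part is $\widetilde{\mathcal E}$, and its curvature at our fixed complex place is $c_1(\overline{\mathcal E})$.

## 2. Preliminaries on mixed Shimura varieties

The structural facts in this section can be found in [Pink90, Chs. 2, 3, 11], [Pink05a, §§2, 4] and [Gao17].

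### 2.1. Special subvarieties and rank

Let $(P,\mathcal D)$ be a connected mixed Shimura datum. We always take $P$ to be the generic Mumford–Tate group. Let $W$ be its unipotent radical, $U\subseteq W$ the part of weight $-2$, and $V=W/U$.

The space $\mathcal D$ is an orbit of $P(\mathbb R)^+U(\mathbb C)$. It is open in a variety $\check{\mathcal D}$ homogeneous under $P(\mathbb C)$. Write $\mathbf u:\mathcal D\to M=\Gamma\backslash\mathcal D$ for the uniformization. The variety $M$, Shimura morphisms and special subvarieties are defined over $\overline{\mathbb Q}$.

The quotient $\mathcal A'$ corresponds to $V/V_0$ for a $P$-submodule $V_0$. For a subgroup $N\subseteq P$, put $U_N=N\cap U$, let $V_N$ be the image of $N\cap W$ in $V$, and set
$$\operatorname{rk}N=\dim U_N+\tfrac12\dim\,(V_N+V_0)/V_0 .$$

A *special* subvariety is the image $\mathbf u(\mathcal Y)$ of a subdatum $(Q,\mathcal Y)$. A *weakly special* subvariety has the form $\mathbf u(N(\mathbb R)^+U_N(\mathbb C)z)$. Here $z\in\mathcal Y$, and $N$ is a connected normal subgroup of $Q$ with semisimple reductive quotient. For either kind of subvariety $Z$, with $N=Q$ in the special case,
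$$\dim Z=\dim Z_0+\tfrac12\dim V_N+\dim U_N. \tag{2.1}$$

Applying (2.1) also to $Z_{\mathcal A}$ and $Z_{\mathcal A'}$ gives $\operatorname{rk}Z=\operatorname{rk}N$. We take this as the definition of rank at arbitrary level. A point lies in $M_{(\le t)}$ exactly when its Mumford–Tate group has rank at most $t$. Ranks are unchanged if we pass to a subdatum $(Q,\mathcal Y)$ and replace $V_0$ by $V_0\cap V_Q$.

### 2.2. Two inputs

A subvariety of $M$, or a morphism to $M$, is *Hodge generic* if it does not factor through a strict special subvariety.

**Theorem 2.1** (Zilber–Pink; [OAI], see [DO, §1]). *Let $Y\subseteq M$ be a Hodge generic closed subvariety. Its intersection with the union of the special subvarieties of codimension greater than $\dim Y$ is not Zariski dense in $Y$.*

**Theorem 2.2** (weak Ax–Schanuel; [GK], [Chiu]). *Let $F$ be an irreducible complex analytic germ in $\mathcal D$, and let $Z$ be the smallest weakly special subvariety containing $\mathbf u(F)$. With Zariski closures taken in $\check{\mathcal D}$ and $M$,*
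$$\dim F^{\rm Zar}+\dim\mathbf u(F)^{\rm Zar}\ge\dim F+\dim Z.$$

### 2.3. Split level

Fix a Levi subgroup $G\subseteq P$. We identify $W$ with $U\times V$, equivariantly for $G$, with group law
$$(u,v)(u',v')=\bigl(u+u'+\tfrac12\Psi(v,v'),\ v+v'\bigr),$$
where $\Psi:V\times V\to U$ is the commutator. Put $\mathbf W=U_{\mathbb C}\times V_{\mathbb R}$. Let $\mathcal D_0\subseteq\mathcal D$ be the set of points that factor through $G$. The action gives a real analytic isomorphism $\mathbf W\times\mathcal D_0\to\mathcal D$, and hence coordinates $(u,v,y)$ on $\mathcal D$.

Call $\Gamma$ *split* if it equals $(\Gamma_U\times\Gamma_V)\rtimes\Gamma_G$, with $\Gamma_U,\Gamma_V$ lattices and $\Gamma_G$ neat. Every congruence subgroup contains a split one. In §§3–6 we assume that $\Gamma$ is split. The following then hold.

1. $G$ acts on $U$ by scalars, and $\Gamma_G$ acts trivially.
2. $M\to\mathcal A$ is an algebraic torsor under the torus $\mathbb T=U_{\mathbb C}/\Gamma_U$. The map $\mathcal A\to M_0$ is an abelian scheme with Betti coordinates $v$.
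3. The map $(u,v,y)\mapsto(n^2u,nv,y)$ induces a Shimura endomorphism $[n]$ of $M$.
4. Pushout along $\chi\in\operatorname{Hom}(\Gamma_U,\mathbb Z)$ gives a symmetric line bundle $\mathcal L_\chi$ on $\mathcal A$, rigidified by the image of $\mathcal D_0$. Its Riemann form is $\chi\circ\Psi$ up to sign. Its pullback to $M$ has a tautological trivialization $s_\chi$.

Fix a basis $e_1,\dots,e_m$ of $\operatorname{Hom}(\Gamma_U,\mathbb Z)$ and declare it orthonormal. Fix a symmetric rigidified ample line bundle $\mathcal L$ on $\mathcal A$ such that all $\mathcal L\pm\mathcal L_{e_j}$ are ample. Its Hermitian form on one fixed fiber defines a norm on $V_{\mathbb R}$ and an operator norm on $\operatorname{End}(\mathcal A)_{\mathbb R}$. Ampleness and nefness can be checked on that fiber [Ge, Prop. 2.1].

## 3. Betti foliations and Betti forms

**Definition 3.1.** A *direction* is a pair $\xi=(U',V')$ of subspaces of $U_{\mathbb R}$ and $V_{\mathbb R}$ such that $V'$ is $G_{\mathbb R}$-stable, $V'\supseteq V_{0,\mathbb R}$, and $\Psi(V',V')\subseteq U'$. Its rank is $\dim U'+\frac12\dim V'/V_{0,\mathbb R}$. It is *rational* if both subspaces are defined over $\mathbb Q$.

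Let $f_\xi$ be the orthogonal projector of $V_{\mathbb R}$ with kernel $V'$. The group $G$ preserves the Riemann form of $\mathcal L$ up to scalars. So $f_\xi$ commutes with $G$ and lies in $\operatorname{End}(\mathcal A)_{\mathbb R}$.

Let $\chi_{\xi,j}$ be the composite of $e_j$ with the orthogonal projector of $U_{\mathbb R}$ with kernel $U'$. These $m$ linear forms have norm at most $1$ and common kernel $U'$. If $\xi$ is rational, so are $f_\xi$ and the $\chi_{\xi,j}$.

The distance
$$\max\bigl\{\|f_\xi-f_{\xi'}\|,\ |\chi_{\xi,1}-\chi_{\xi',1}|,\dots,|\chi_{\xi,m}-\chi_{\xi',m}|\bigr\}$$
makes the directions of rank at most $t$ a compact metric space. Indeed, the conditions in Definition 3.1 are closed in a product of Grassmannians.

The set $\mathbf W_\xi=U'_{\mathbb C}\times V'$ is a subgroup of $\mathbf W$. The *leaves* of $\xi$ are the sets $w\mathbf W_\xi\times\mathcal D_0$ for $w\in\mathbf W$. They are the fibers of a real analytic submersion $\mathcal D\to\mathbf W/\mathbf W_\xi$.

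For $\chi\in U_{\mathbb R}^\vee$, the function $\lambda_\chi=2\pi\operatorname{Im}\chi(u)$ descends to $M(\mathbb C)$. Let $\omega_\xi$ be the pullback to $M$ of the Betti form of $f_\xi^*\mathcal L$ [Ge, §4.3]. It is a semipositive $(1,1)$-form with kernel $\{f_\xi(dv)=0\}$. Put
$$\eta_\xi=\frac{\sqrt{-1}}{\pi}\sum_{j=1}^m\frac{\partial\lambda_{\chi_{\xi,j}}\wedge\bar\partial\lambda_{\chi_{\xi,j}}}{\cosh^2\lambda_{\chi_{\xi,j}}}.$$
Both forms are semipositive, real analytic, and continuous in $\xi$.

**Lemma 3.2.** *Each leaf is open in a smooth locally closed algebraic subvariety of $\check{\mathcal D}$. The kernel of $\omega_\xi+\eta_\xi$ at a point is the tangent space of the leaf through it.*

*Proof.* Let $Q\subseteq P_{\mathbb R}$ be the subgroup $(U'\times V')\rtimes G_{\mathbb R}$, and let $y\in\mathcal D_0$. The Lie algebra of $Q$ is a real Hodge substructure at $y$. So the orbit $Q(\mathbb C)y\subseteq\check{\mathcal D}$ has complex dimension
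$$\dim U'+\tfrac12\dim V'+\dim\mathcal D_0.$$
It contains the manifold $\mathbf W_\xi\times\mathcal D_0$, which has the same real dimension and is therefore open in it. The other leaves are translates of this one by elements of $P(\mathbb C)$.

Since $\Psi$ is real, the functions $f_\xi(v)$ and $\lambda_{\chi_{\xi,j}}$ are constant along each leaf. Leaves are complex submanifolds, so their tangent spaces lie in the kernel. Conversely, the kernel projects into $V'\times T_y\mathcal D_0$ and meets $U_{\mathbb C}$ in $U'_{\mathbb C}$. Its dimension is thus at most that of a leaf. ∎

**Lemma 3.3.** *Let $T=\mathbf u(\mathcal Y)$ be the special subvariety attached to $(Q,\mathcal Y)$. Suppose that $T_0=M_0$ and $V_Q\supseteq V_0$. Then $\xi=(U_{Q,\mathbb R},V_{Q,\mathbb R})$ is a rational direction of rank $\operatorname{rk}T$, and*
$$[n]T\subseteq T_\xi:=\mathbf u(\mathbf W_\xi\times\mathcal D_0)$$
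*for some $n\ge1$.*

*Proof.* As $T_0$ contains a Hodge generic point of $M_0$, the group $Q$ surjects onto $P/W$. Levi subgroups are conjugate, so $Q'=w^{-1}Qw$ contains $G$ for some $w=(u_0,v_0)\in W(\mathbb Q)$.

The Lie algebra of $Q'\cap W$ is $G$-stable, hence graded by weight. Therefore $Q'\cap W=U_Q\times V_Q$, and $\xi$ is a direction.

Suppose that a point $(u,v,y)$ factors through $Q'_{\mathbb C}$. Take a value of the weight cocharacter of $y$ that acts on $V$ by $2$ and on $U$ by $4$. The commutator of $(u,v)$ with it is $(-3u,-v)$, and this lies in $Q'(\mathbb C)$. Hence $(u,v)\in\mathbf W_\xi$. It follows that $\mathcal Y\subseteq w\mathbf W_\xi\times\mathcal D_0$. Now choose $n$ with $(n^2u_0,nv_0)\in\Gamma$. ∎

## 4. Nondegeneracy

In §§4–6, $X$ is smooth of dimension $d\ge1$ and $\iota:X\to M$ is Hodge generic. We omit $\iota^*$ from the notation. The next proposition adapts [Ge, Thm. 5.9] to our foliations.

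**Proposition 4.1.** *Suppose $X^{\deg}(t)\ne X_{\mathbb C}$, and let $\xi$ be a direction of rank at most $t$. Then $\omega_\xi+\eta_\xi$ is positive definite on a dense open subset of $X(\mathbb C)$.*

*Proof.* Points are weakly special of rank $0$. So $\iota$ is generically finite, since otherwise its fibers would show that $X^{\deg}(t)=X_{\mathbb C}$. By real analyticity it suffices to find one point of positivity. Suppose there is none.

There are countably many connected normal $\mathbb Q$-subgroups $N\subseteq P$. Each gives a quotient Shimura morphism $M\to M/N$. Choose $x\in X(\mathbb C)$ such that:

- $\iota$ is an immersion at $x$, and $\iota(x)$ is Hodge generic;
- for every $N$, the local fiber dimension of $X\to M/N$ at $x$ is the generic one;
- the rank of $\omega_\xi+\eta_\xi$ on $X$ is maximal at $x$.

This is possible because the last condition defines a nonempty open set, and the others exclude countably many strict subvarieties.

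Lift a neighborhood of $x$ to $\mathcal D$, with $x$ going to $z$. By Lemma 3.2 and the constant rank theorem, this lift meets the leaf $\mathcal F$ through $z$ in a germ $F$ of complex manifold of positive dimension.

Let $Y\subseteq X_{\mathbb C}$ be the Zariski closure of the corresponding germ at $x$. Let $Z$ be the smallest weakly special subvariety containing $\iota(Y)$. Then $F$ lies in a component $\widetilde Z=N(\mathbb R)^+U_N(\mathbb C)z$ of $\mathbf u^{-1}(Z)$. Since $z$ is Hodge generic, $N$ is normal in $P$.

Let $T_1\subseteq T_z\widetilde Z$ be the tangent space to the orbit of $(N\cap W)(\mathbb R)U_N(\mathbb C)$. The map $dv$ sends $T_1$ onto $V_{N,\mathbb R}$ with kernel $U_{N,\mathbb C}$. The subspace $T_1\cap T_z\mathcal F$ maps into $V'$ with kernel inside $U'_{\mathbb C}$. So its real codimension in $T_1$ is at least
$$2(\dim U_N-\dim U')+\dim\,(V_{N,\mathbb R}+V')/V'\ \ge\ 2(\operatorname{rk}N-t).$$
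Here we used $V'\supseteq V_{0,\mathbb R}$.

Both $\mathcal F$ and $\widetilde Z$ are open in smooth algebraic subvarieties of $\check{\mathcal D}$. Therefore
$$\dim F^{\rm Zar}\le\dim_{\mathbb C}(T_z\mathcal F\cap T_z\widetilde Z)\le\dim Z-(\operatorname{rk}N-t).$$
Theorem 2.2 now gives
$$\dim Y\ge\dim F+\operatorname{rk}N-t>\operatorname{rk}N-t.$$

The variety $Y$ lies in the fiber of $X\to M/N$ through $x$. By the choice of $x$, every component of every nonempty fiber of this map has dimension at least $\dim Y>0$. Each such component maps into a weakly special subvariety of rank $\operatorname{rk}N$. Hence $X^{\deg}(t)=X_{\mathbb C}$, a contradiction. ∎

## 5. Adelic line bundles on torus torsors

### 5.1. Overview

We work over a number field over which $\iota$, the torsor and $\operatorname{End}(\mathcal A)$ are defined. We use the following results of Yuan–Zhang [YZ], in the form recalled in [Ge, §6].

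**(a)** A symmetric rigidified line bundle on $\mathcal A$ has a unique invariant adelic extension. The extension is additive, and it is nef if the bundle is ample. Its height is the Néron–Tate height $\hat h$, and its curvature is the Betti form.

**(b)** For nef adelic line bundles on $X$ whose metrics are smooth on $X(\mathbb C)$,
$$[\widetilde{\mathcal E}_1\cdots\widetilde{\mathcal E}_d]=\int_{X(\mathbb C)}c_1(\overline{\mathcal E}_1)\wedge\dots\wedge c_1(\overline{\mathcal E}_d).$$
See also [Guo].

**(c)** For nef $\overline{\mathcal E},\overline{\mathcal H}$ on $X$,
$$\widehat{\operatorname{vol}}(\overline{\mathcal E}-\overline{\mathcal H})\ge[\overline{\mathcal E}^{\,d+1}]-(d+1)[\overline{\mathcal E}^{\,d}\,\overline{\mathcal H}].$$

Write $\widetilde{\mathcal E}\preceq\widetilde{\mathcal E}'$ if the difference is the sum of a nef class and a limit of effective model divisors. Such a difference has nonnegative intersection with nef classes. So intersection numbers of nef classes are monotone for $\preceq$.

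**Lemma 5.1.** *Let $\overline{\mathcal E},\overline{\mathcal H}$ be nef, and let $\alpha>0$ be rational with*
$$[\widetilde{\mathcal E}^d]>d\alpha\,[\widetilde{\mathcal E}^{d-1}\widetilde{\mathcal H}].$$
*Then $h_{\overline{\mathcal E}}\ge\alpha h_{\overline{\mathcal H}}-O(1)$ on a dense Zariski open subset of $X$.*

*Proof.* We argue as in [Ge, Prop. 7.5]. Let $\overline{\mathcal N}$ be the pullback of a Hermitian line bundle of degree $1$ on the ring of integers. For an integer $\beta>0$, (c) gives
$$\widehat{\operatorname{vol}}(\overline{\mathcal E}+\beta\overline{\mathcal N}-\alpha\overline{\mathcal H})\ge(d+1)\beta\bigl([\widetilde{\mathcal E}^d]-d\alpha[\widetilde{\mathcal E}^{d-1}\widetilde{\mathcal H}]\bigr)-O(1).$$
This is positive for large $\beta$. A multiple of the bundle then has a nonzero effective section, and its height is nonnegative where that section does not vanish. ∎

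### 5.2. The absolute value of an adelic divisor

**Lemma 5.2.** *Let $\overline\Lambda$ be an adelic $\mathbb Q$-divisor on $X$ with zero underlying divisor and Green function $\lambda$. There is an adelic $\mathbb Q$-divisor $|\overline\Lambda|$ with Green function $|\lambda|$ at the non-archimedean places and $\log(e^\lambda+e^{-\lambda})$ at the archimedean ones. It has the following properties.*

1. *If $\overline{\mathcal E}+\overline\Lambda$ and $\overline{\mathcal E}-\overline\Lambda$ are nef, then $\overline{\mathcal E}+|\overline\Lambda|$ is nef. If moreover the metrics are smooth on $X(\mathbb C)$, then*
$$c_1(\overline{\mathcal E}+|\overline\Lambda|)\ge\frac{\sqrt{-1}}{\pi}\,\frac{\partial\lambda\wedge\bar\partial\lambda}{\cosh^2\lambda}.$$
2. *For rational numbers $c_j$ with $|c_j|\le1$, we have $\bigl|\sum_jc_j\widetilde\Lambda_j\bigr|\preceq\sum_j|\widetilde\Lambda_j|$.*

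*Proof.* Choose a quasi-projective integral model $\mathcal U$ of $X$ on which the data are defined and on which the underlying divisor of $\overline\Lambda$ is zero.

Let $(D_1,g_1)$ and $(D_2,g_2)$ be arithmetic $\mathbb Q$-divisors on a projective model of $\mathcal U$, with $D_1=D_2$ on $\mathcal U$. After a blow-up outside $\mathcal U$ we can write $D_1-D_2=E_1-E_2$, with $E_1,E_2$ effective, $\mathbb Q$-Cartier and disjoint. Define
$$(D_1,g_1)\vee(D_2,g_2)=\bigl(D_1+E_2,\ \log(e^{g_1}+e^{g_2})\bigr).$$
This operation is symmetric and monotone, and it commutes with adding a common divisor. It therefore preserves Cauchy sequences for the boundary topology and extends to adelic divisors. Put $|\overline\Lambda|=\overline\Lambda\vee(-\overline\Lambda)$.

Suppose both $(D_i,g_i)$ are nef. The new metric is semipositive, because $\log(e^a+e^b)$ is convex and increasing in $(a,b)$. An integral curve on the model cannot lie in both $E_1$ and $E_2$; say it does not lie in $E_2$. The new divisor is the sum of $(D_1,g_1)$ and the effective divisor $(E_2,\log(1+e^{g_2-g_1}))$. So it has nonnegative degree on the curve.

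Thus $\vee$ preserves nef model divisors, and hence their limits, the strongly nef adelic divisors. An adelic divisor $\overline D$ is nef if $k\overline D+\overline B$ is strongly nef for a fixed strongly nef $\overline B$ and all $k\ge1$. We can use the same $\overline B$ for two nef divisors. Adding $\overline B/k$ to both shows that $\vee$ preserves nefness. Since
$$\overline{\mathcal E}+|\overline\Lambda|=(\overline{\mathcal E}+\overline\Lambda)\vee(\overline{\mathcal E}-\overline\Lambda),$$
this bundle is nef. Its curvature is
$$c_1(\overline{\mathcal E})+\tanh(\lambda)\,c_1(\overline\Lambda)+\frac{\sqrt{-1}}{\pi}\frac{\partial\lambda\wedge\bar\partial\lambda}{\cosh^2\lambda}.$$
The first two terms form a convex combination of the semipositive forms $c_1(\overline{\mathcal E}\pm\overline\Lambda)$. This proves (1).

For model divisors on a common normal model, (2) is the triangle inequality for multiplicities. The general case follows by passing to the limit. ∎

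### 5.3. Canonical heights

For an integral character $\chi$, give $\mathcal L_\chi$ its invariant adelic metric, normalized by the rigidification. Put $\overline\Lambda_\chi=\widehat{\operatorname{div}}(s_\chi)$ on $M$. Its class is the pullback of $\overline{\mathcal L}_\chi$. Its Green function at a place $\nu$ is $\lambda_{\chi,\nu}=-\log\|s_\chi\|_\nu$.

The functions $\lambda_{\chi,\nu}$ are additive in $\chi$, and invariance of the metric says that
$$\lambda_{\chi,\nu}\circ[n]=n^2\lambda_{\chi,\nu}.$$
At our fixed complex place, $\lambda_{\chi,\nu}$ is the function $\lambda_\chi$ of §3. Indeed, their difference is $\mathbb T$-invariant, so it is a continuous function on $\mathcal A(\mathbb C)$. It is bounded on each fiber and is multiplied by $4$ under $[2]$, so it vanishes.

Extend these definitions linearly in $\chi$. For $x\in M(\overline{\mathbb Q})$ put
$$\|\chi\|_x=\sum_\nu|\lambda_{\chi,\nu}(x)|,$$
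where the sum runs over the places of a field of definition, with the weights used for heights. This is a seminorm in $\chi$. For a rational direction $\xi$ define
$$\hat h_\xi(x)=\hat h_{f_\xi^*\mathcal L}(x)+\sum_{j=1}^m\|\chi_{\xi,j}\|_x.$$

**Lemma 5.3.** *In the situation of Lemma 3.3, $\hat h_\xi$ vanishes on $T(\overline{\mathbb Q})$.*

*Proof.* Since $\hat h_\xi\circ[n]=n^2\hat h_\xi$, we may assume $x\in T_\xi(\overline{\mathbb Q})$. The variety $T_\xi$ is special and stable under every $[k]$. Its image in $\mathcal A$ is killed by a multiple of $f_\xi$, so $\hat h_{f_\xi^*\mathcal L}(x)=0$.

Let $\chi$ be an integral character vanishing on $U'$, and let $s\in M_0$ be the image of $x$. Let $C$ be the Zariski closure of the image of the fiber $(T_\xi)_s$ in the $\mathbb G_m$-torsor $\mathcal L_{\chi,s}^\times$. Since $\lambda_\chi=0$ on $T_\xi(\mathbb C)$, this constructible image lies in the unit circle bundle. Hence $C(\mathbb C)$ is compact and $C$ is complete.

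It follows that every $\lambda_{\chi,\nu}$ is bounded on $C$. So $k^2\lambda_{\chi,\nu}(x)=\lambda_{\chi,\nu}([k]x)$ is bounded in $k$, and $\lambda_{\chi,\nu}(x)=0$. ∎

Finally, fix a projective embedding of $X$ and put
$$\overline{\mathcal H}=\overline{\mathcal O(1)}+\overline{\mathcal L}+\sum_{j=1}^m\bigl(\overline{\mathcal L}+|\overline\Lambda_{e_j}|\bigr),\qquad h=h_{\overline{\mathcal H}}.$$
Here $\mathcal O(1)$ carries the Fubini–Study metric at infinity. By Lemma 5.2, $\overline{\mathcal H}$ is nef. Its height dominates the naive height, and
$$\hat h_{\mathcal L}(x)\le h(x),\qquad\|\chi\|_x\le|\chi|\,h(x). \tag{5.1}$$
Moreover, for rational $\epsilon\in(0,1]$ and rational $\chi$ with $|\chi|\le1$,
$$\epsilon\widetilde{\mathcal L}+|\widetilde\Lambda_\chi|\preceq\widetilde{\mathcal H}. \tag{5.2}$$

## 6. Approximation of directions

**Theorem 6.1.** *Suppose $X^{\deg}(t)\neq X_{\mathbb C}$. There are constants $c_1,c_2>0$ and a dense Zariski open subset $X^\circ\subseteq X$ such that*
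$$\hat h_\xi(x)\ge c_1h(x)-c_2$$
*for all $x\in X^\circ(\overline{\mathbb Q})$ and all rational directions $\xi$ of rank at most $t$.*

### 6.1. A nef bundle for each direction

**Lemma 6.2.** *For every rational $\epsilon>0$ there is an integer $R\ge1$ such that $\epsilon\mathcal L+Rf_\xi^*\mathcal L\pm\mathcal L_{\chi_{\xi,j}}$ is ample for all rational directions $\xi$ and all $j$.*

*Proof.* Let $H$ be the Hermitian form of $\mathcal L_{\chi_{\xi,j}}$ on the fixed fiber. Its norm is at most a constant $C$ independent of $\xi$ and $j$. It vanishes on $V'\times V'$, because $\Psi(V',V')\subseteq U'$. Write $v=(v-f_\xi v)+f_\xi v$. Then
$$|H(v,v)|\le3C\,|v|\,|f_\xi v|\le\frac\epsilon2|v|^2+\frac{9C^2}{2\epsilon}|f_\xi v|^2 .$$
Any positive integer $R\ge9C^2/(2\epsilon)$ works. ∎

For $\epsilon\le1$, for $R$ as in the lemma, and for a rational direction $\xi$, put
$$\overline{\mathcal E}_\xi=R\,f_\xi^*\overline{\mathcal L}+\sum_{j=1}^m\Bigl(\epsilon\overline{\mathcal L}+R\,f_\xi^*\overline{\mathcal L}+|\overline\Lambda_{\chi_{\xi,j}}|\Bigr).$$
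By Lemmas 5.2 and 6.2, this bundle is nef and
$$c_1(\overline{\mathcal E}_\xi)\ge R\,\omega_\xi+\eta_\xi. \tag{6.1}$$
By (5.2),
$$\widetilde{\mathcal E}_\xi\preceq(m+1)\bigl(Rf_\xi^*\widetilde{\mathcal L}+\widetilde{\mathcal H}\bigr). \tag{6.2}$$

### 6.2. Proof of Theorem 6.1

Let $\mathcal K$ be the closure of the set of rational directions of rank at most $t$. It is compact. It therefore suffices to fix $\xi_0\in\mathcal K$ and prove the inequality for all rational directions in some neighborhood of $\xi_0$.

*Step 1: choice of the slope.* Let $b$ be the maximal rank of $\omega_{\xi_0}$ on $X(\mathbb C)$. It is attained on a nonempty open set. By Proposition 4.1, $\omega_{\xi_0}+\eta_{\xi_0}$ is positive definite at some point of that set. At this point $\eta_{\xi_0}$ is positive definite on the kernel of $\omega_{\xi_0}$. Hence the function
$$I(\xi)=\int_{X(\mathbb C)}\omega_\xi^{\,b}\wedge\eta_\xi^{\,d-b}$$
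is positive at $\xi_0$. It is lower semicontinuous by Fatou's lemma. Fix $c$ with $0<c<I(\xi_0)$.

For $0\le k\le d-1$ put
$$\mu_k(\xi)=\int_{X(\mathbb C)}\omega_\xi^{\,k}\wedge c_1(\overline{\mathcal H})^{d-k}.$$
The Betti form of $f^*\mathcal L$ is quadratic in $f$, with values in the span of the Betti forms of finitely many ample bundles. So by (b), $\mu_k(\xi)$ is finite and polynomial in $f_\xi$. By the definition of $b$, we have $\mu_k(\xi_0)=0$ for $k>b$. Set
$$C=1+(m+1)^{d-1}\sum_{k=0}^{d-1}\binom{d-1}{k}\mu_k(\xi_0),$$
and fix a rational number $\alpha$ with $0<\alpha<c/(dC)$. Neither $\epsilon$ nor $R$ has entered this choice.

*Step 2: choice of the other constants.* Choose a rational $\epsilon\in(0,1]$ with $m\epsilon\le\alpha/4$. Then choose $R$ by Lemma 6.2. Finally choose $\delta>0$ so small that
$$8(m+1)R\delta^2+2m\delta\le\alpha/4, \tag{6.3}$$
and that every direction $\xi$ within distance $\delta$ of $\xi_0$ satisfies
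$$I(\xi)\ge c,\qquad(m+1)^{d-1}\sum_{k=0}^{d-1}\binom{d-1}{k}R^k\mu_k(\xi)\le CR^b. \tag{6.4}$$
This is possible because both inequalities in (6.4) are strict at $\xi_0$.

*Step 3: the height lower bound.* Fix one rational direction $\xi$ within distance $\delta$ of $\xi_0$. By (b), (6.1), (6.2) and (6.4),
$$[\widetilde{\mathcal E}_\xi^{\,d}]\ge cR^b,\qquad[\widetilde{\mathcal E}_\xi^{\,d-1}\widetilde{\mathcal H}]\le CR^b.$$
Lemma 5.1 gives a dense Zariski open subset of $X$ on which
$$h_{\overline{\mathcal E}_\xi}\ge\alpha h-O(1). \tag{6.5}$$

*Step 4: the height upper bound.* Let $\xi'$ be any rational direction within distance $\delta$ of $\xi_0$. It lies within distance $2\delta$ of $\xi$. The Néron–Tate height is a positive semidefinite quadratic form, and $\hat h_{\varphi^*\mathcal L}\le\|\varphi\|^2\hat h_{\mathcal L}$ by [Ge, Lem. 6.9]. Together with (5.1), this gives
$$\hat h_{f_\xi^*\mathcal L}(x)\le2\hat h_{f_{\xi'}^*\mathcal L}(x)+8\delta^2h(x),\qquad\|\chi_{\xi,j}\|_x\le\|\chi_{\xi',j}\|_x+2\delta h(x).$$
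Also $\log(e^\lambda+e^{-\lambda})\le|\lambda|+\log2$. Therefore
$$h_{\overline{\mathcal E}_\xi}\le2(m+1)R\,\hat h_{\xi'}+\bigl(8(m+1)R\delta^2+m\epsilon+2m\delta\bigr)h+O(1).$$
By (6.3) and the choice of $\epsilon$, the coefficient of $h$ is at most $\alpha/2$. Comparing with (6.5), we obtain
$$2(m+1)R\,\hat h_{\xi'}\ge\frac\alpha2\,h-O(1).$$
Neither the open set nor the constants depend on $\xi'$. ∎

## 7. Proof of the main theorem

**Proposition 7.1.** *Let $\Gamma$ be split, let $X$ be smooth of dimension $d\ge1$, and let $\iota$ be Hodge generic. Suppose $X^{\deg}(t)\ne X_{\mathbb C}$. Then the algebraic points of $\iota^{-1}(M_{(\le t)})$ in some dense Zariski open subset of $X$ have bounded height.*

*Proof.* Taking $Y=X$ and $Z=M$ in Definition 1.1 shows that $\operatorname{rk}M-t\ge d$. Let $T$ be a special subvariety of rank at most $t$, attached to $(Q,\mathcal Y)$. By (2.1),
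$$\operatorname{codim}_MT=(\dim M_0-\dim T_0)+\tfrac12\dim V_0/(V_0\cap V_Q)+(\operatorname{rk}M-\operatorname{rk}T).$$
The first two terms are nonnegative, and the last is at least $d$.

Apply Theorem 2.1 to the closure of $\iota(X)$. It shows that the preimages of all $T$ of codimension greater than $d$ lie in one strict closed subset of $X$.

Every remaining $T$ satisfies $T_0=M_0$ and $V_Q\supseteq V_0$. By Lemmas 3.3 and 5.3, $\hat h_\xi$ vanishes on $T(\overline{\mathbb Q})$ for some rational direction $\xi$ of rank at most $t$. Theorem 6.1 gives $h(x)\le c_2/c_1$ for all $x\in X^\circ(\overline{\mathbb Q})$ with $\iota(x)\in T$. ∎

*Proof of Theorem C.* Let $\Xi$ be the set in the theorem. We show by induction on $\dim Y$ that $\Xi\cap Y$ has bounded height for every closed subvariety $Y\subseteq X$ over $\overline{\mathbb Q}$. The case of a point is clear. For $\dim Y\ge1$ it suffices to treat a dense open subset of $Y$.

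Let $(Q,\mathcal Y)$ define the smallest special subvariety containing $\iota(Y)$. Choose a split congruence subgroup inside $\Gamma\cap Q(\mathbb Q)$, and let $M'\to M$ be the resulting finite Shimura morphism.

Take a component of $Y\times_MM'$ that dominates $Y$, and let $Y'$ be its smooth locus. The map $Y'\to Y$ is dominant and quasi-finite, and $Y'\to M'$ is Hodge generic. By §2.1, points of $Y'$ above $\Xi$ map into $M'_{(\le t)}$, and $Y'^{\deg}(t)$ maps into $X^{\deg}(t)$.

If $Y'^{\deg}(t)=Y'_{\mathbb C}$, then $\Xi$ misses the image of $Y'$. Otherwise Proposition 7.1 bounds the height of the points above $\Xi$ on a dense open subset of $Y'$. In both cases $\Xi$ has bounded height on a dense open subset of $Y$. ∎

## 8. Applications

### 8.1. Semiabelian schemes

*Proof of Theorem B.* Let $M$ be the product of the $r$ Poincaré torsors over $\mathfrak A_g\times(\mathfrak A_g^\vee)^r$, taken over one component of the moduli space. It is a connected mixed Shimura variety; see [Pink90, Ch. 10], [BE] and [DO, §6]. Let $\iota:X\to M$ be the classifying map.

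A point $x\in\mathcal G_s$ corresponds to the 1-motive $[\mathbb Z\to\mathcal G_s]$ with $1\mapsto x$. The group $P$ acts faithfully on the rational Hodge realization $\mathsf H$ of this 1-motive. In terms of the weight graded pieces of $\mathsf H$,
$$U=\operatorname{Hom}(\mathrm{gr}_0,\mathrm{gr}_{-2}),\qquad V=\operatorname{Hom}(\mathrm{gr}_0,\mathrm{gr}_{-1})\oplus\operatorname{Hom}(\mathrm{gr}_{-1},\mathrm{gr}_{-2}).$$
Take for $V_0$ the second summand, so that $\mathcal A'=\mathfrak A_g$.

Suppose $x$ lies in a subgroup of dimension at most $t$, with identity component $H$. A nonzero multiple of $x$ lies in $H$. So $\mathsf H$ has a mixed Hodge substructure with underlying space $H_1(H,\mathbb Q)\oplus\mathbb Qe$, where $e$ generates $\mathrm{gr}_0$.

The Mumford–Tate group $Q$ of $\iota(x)$ preserves this subspace. Hence
$$\operatorname{Lie}(Q\cap W)\,e\subseteq H_1(H,\mathbb Q).$$
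Evaluation at $e$ therefore embeds $U_Q$ in the first homology of the toric part of $H$. It also embeds $(V_Q+V_0)/V_0$ in the first homology of the abelian quotient of $H$. Thus $\operatorname{rk}Q\le\dim H\le t$, and $\iota(x)\in M_{(\le t)}$.

Now suppose $\iota(Y)$ lies in a weakly special $Z$. Then $\tau(Y)$ is at most the toric fiber dimension of $Z$. The image of $Z$ in $\mathfrak A_g$ is weakly special and contains the image of $\bar Y$. By [Ge, Prop. 3.6, Lem. 5.2], its relative dimension is at least $\operatorname{rel.dim}\langle\bar Y\rangle$. So
$$\delta_v(Y)\le\operatorname{rk}Z-\dim Y.$$
The locus of Definition 1.1 is therefore contained in that of §1.2, and Theorem C applies. ∎

When $S$ is a point, weakly special subvarieties meet $\mathcal G$ in finite unions of cosets [DO, Prop. 6.4]. The smallest coset containing $Y$ then has dimension at most $\dim\langle\bar Y\rangle+\tau(Y)$. So $X^{\deg}(t)$ lies in the usual $t$-anomalous locus, and we recover the bounded height theorems of Habegger and Kühne for exact intersections.

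### 8.2. Abelian schemes

*Proof of Theorem A.* Pass to a finite étale cover of $S$ over which $\mathcal A$ has a level structure. This is compatible with the degeneracy locus [Ge, Def. 8.2]. Then apply Theorem B with $r=0$. ∎

### 8.3. A question

Theorem 6.1 also controls points that are merely close in height to the special subvarieties of Lemma 3.3. Theorem 2.1 concerns exact intersections only. Our argument therefore does not reach the variant with $\epsilon$-height neighborhoods mentioned after [Ge, Conj. 9.6].

**Question 8.1.** Does Theorem A remain true, for some $\epsilon>0$, when $\mathcal A_{(\le t)}$ is replaced by its $\epsilon$-height neighborhood?

## References

- [BCGT] F. Barroero, L. Capuano, T. Ge, F. Tropeano, *Degeneracy loci and unlikely intersections in abelian schemes*, arXiv:2610.06518.
- [BE] D. Bertrand, B. Edixhoven, *Pink's conjecture on unlikely intersections and families of semi-abelian varieties*, J. Éc. polytech. Math. 7 (2020).
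- [BMZ] E. Bombieri, D. Masser, U. Zannier, *Anomalous subvarieties—structure theorems and applications*, IMRN (2007).
- [CL] A. Chambert-Loir, *Géométrie d'Arakelov et hauteurs canoniques sur des variétés semi-abéliennes*, Math. Ann. 314 (1999).
- [Chiu] K. C. T. Chiu, *Ax–Schanuel for variations of mixed Hodge structures*, arXiv:2101.10968.
- [DO] G. A. Dill, N. Ottolini, *On the Zilber–Pink conjecture for complex semiabelian varieties*, arXiv:2612.22379.
- [Fer] L. Ferrigno, *Unlikely intersections with CM abelian varieties in a family and explicit bounds for canonical heights under endomorphisms*, arXiv:2601.05919.
- [Gao17] Z. Gao, *Towards the André–Oort conjecture for mixed Shimura varieties: the Ax–Lindemann theorem and lower bounds for Galois orbits of special points*, J. Reine Angew. Math. 732 (2017).
- [Gao20] Z. Gao, *Generic rank of Betti map and unlikely intersections*, Compos. Math. 156 (2020).
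- [GK] Z. Gao, B. Klingler, *The Ax–Schanuel conjecture for variations of mixed Hodge structures*, Math. Ann. 388 (2024).
- [Ge] T. Ge, *Intersecting subvarieties of abelian schemes with group subschemes I*, arXiv:2411.16108.
- [Guo] R. Guo, *An integration formula of Chern forms on quasi-projective varieties*, arXiv preprint, 2023.
- [Hab09a] P. Habegger, *On the bounded height conjecture*, IMRN (2009).
- [Hab09b] P. Habegger, *Intersecting subvarieties of abelian varieties with algebraic subgroups of complementary dimension*, Invent. Math. 176 (2009).
- [Hab10] P. Habegger, *Weakly bounded height on modular curves*, Acta Math. Vietnam. 35 (2010).
- [Küh20] L. Kühne, *The bounded height conjecture for semiabelian varieties*, Compos. Math. 156 (2020).
- [Küh22] L. Kühne, *Points of small height on semiabelian varieties*, J. Eur. Math. Soc. 24 (2022).
- [OAI] OpenAI, proof of the Zilber–Pink conjecture for mixed Shimura varieties, with Lean formalization, 2026; cited as [Ope26a] in [DO].
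- [Pink90] R. Pink, *Arithmetical compactification of mixed Shimura varieties*, Bonner Math. Schriften 209 (1990).
- [Pink05a] R. Pink, *A combination of the conjectures of Mordell–Lang and André–Oort*, Progr. Math. 235 (2005).
- [Pink05b] R. Pink, *A common generalization of the conjectures of André–Oort, Manin–Mumford, and Mordell–Lang*, preprint, 2005.
- [Sil] J. H. Silverman, *Heights and the specialization map for families of abelian varieties*, J. Reine Angew. Math. 342 (1983).
- [YZ] X. Yuan, S.-W. Zhang, *Adelic line bundles on quasi-projective varieties*, arXiv:2105.13587.
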